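# Plateau's laws in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an Almgren almost minimal set close to $\mathbf Y\times\mathbb R^{n-1}$ or $\mathbf T\times\mathbb R^{n-2}$ is a $C^{1,\gamma}$ perturbation of that cone. The dimension and codimension are arbitrary. We assume no bound on mean curvature, no separation or cycle structure, and no point of prescribed density. In codimension one this extends Taylor's structure theorem for soap films to all dimensions.

## 1. Introduction

Fix $1\le n<N$ and $0<\alpha\le1$. Let $E$ be relatively closed in an open set $U\subset\mathbb R^N$, with $\mathcal H^n\llcorner E$ locally finite and of support $E$. We call $E$ **$\kappa$-minimal** if
$$\mathcal H^n(E\cap W)\le(1+\kappa^2\delta^{2\alpha})\,\mathcal H^n(\Phi(E\cap W))$$
whenever $\Phi$ is Lipschitz, $W=\{\Phi\ne\mathrm{id}\}$, and $W\cup\Phi(W)$ has diameter $\delta$ and lies in a compact ball in $U$. Locally these are Almgren's $(\mathbf M,\varepsilon,\delta)$-minimal sets with a power gauge. *Minimal* means $0$-minimal.

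Let $\mathbf Y\subset\mathbb R^2$ be three rays meeting at $120^\circ$. Let $\mathbf T\subset\mathbb R^3$ be the cone over the edges of a regular tetrahedron. The **model cone of type $\ell=0,1,2$** is
$$C=C_0\times\mathbb R^m\subset\mathbb R^{N-m}\times\mathbb R^m,\qquad m=n-\ell,$$
where $C_0=\{0\},\mathbf Y,\mathbf T$ respectively.

### Previous results

- Almgren [A] proved regularity near planes. Taylor [T] proved that for $n=2$, $N=3$, every point has a neighbourhood in which $E$ is a $C^{1,\gamma}$ image of a model cone. David [D1, D2] extended this theory to $n=2$ and any $N$.
- White [W1] announced the higher-dimensional version of Taylor's theorem in the 1980s. To my knowledge no proof has appeared; see the accounts in [CES, §1] and [MN, §2.6].
- Simon [S2] proved regularity near $\mathbf Y\times\mathbb R^{n-1}$ for stationary varifolds. Colombo, Edelen and Spolaor [CES] treated $\mathbf T\times\mathbb R^{n-2}$ for varifolds of bounded mean curvature under a "no-holes" hypothesis. They verified that hypothesis in codimension one when the varifold has an associated cycle structure. General almost minimal sets need not have bounded mean curvature, and come with no cycle structure.
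- Caselli and Lihn [CL] recently showed, for $n=2$, $N=3$, that closeness to $\mathbf T$ forces a tetrahedral point. This answered a question of David (see also [L]) and classified the entire minimal sets in $\mathbb R^3$.

### New results

**Theorem 1.** Let $C$ be a model cone and $\gamma=\alpha/4$. There are $\varepsilon_0,K>0$, depending only on $N$ and $\alpha$, with the following property. Suppose that $E$ is $\kappa$-minimal in $B_1$, that $E\cap B_{1/2}\neq\emptyset$, and that
$$\int_{E\cap B_1}\operatorname{dist}(X,C)^2\,d\mathcal H^n+\kappa\le\varepsilon^2\le\varepsilon_0^2 .$$
Then there is a diffeomorphism $\Psi$ of $B_{1/2}$ onto its image such that
$$\|\Psi-\mathrm{id}\|_{C^{1,\gamma}}\le K\varepsilon,\qquad E\cap B_{1/2}=\Psi^{-1}(C).$$

For $n\ge3$ this is new for both $\ell=1$ and $\ell=2$. For $\ell=2$ it is new even when $\kappa=0$.

**Corollary 2 (Plateau's laws).** Let $N=n+1$ and let $E$ be $\kappa$-minimal. Then $E=E_0\sqcup E_1\sqcup E_2\sqcup E_*$, where:

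1. At each point of $E_\ell$ the tangent cone is unique and congruent to the model cone of type $\ell$. Near that point, $E$ is the image of this cone under an ambient $C^{1,\gamma}$ diffeomorphism.
2. $E_*$ is relatively closed and has Hausdorff dimension at most $n-3$. It is discrete if $n=3$.

**Corollary 3.** A minimal set in all of $\mathbb R^N$ that has a model cone $C$ as a blow-down is a translate of $C$.

### Method

The starting point is an idea of Wang [Wa]. The stability inequality of a surface with junctions contains a junction term of unknown sign. Wang observed that, since the conormals sum to zero, this term cancels over a suitable family of compatible test functions.

In §3 we combine this idea with Ros's harmonic one-forms [R]. We show that a surface with only triple junctions that is asymptotic to $\mathbf T$ is unstable. For minimizers, the consequence we need also follows from [CL]. Our argument is different and uses only stability.

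The other new step is a dilation competitor (§4), which controls the tilt of $E$ along the axis of $C$. Together, the two steps prevent the excess from concentrating on the axis (§6). This replaces the no-holes hypothesis in the blow-up method of [S2, CES].

## 2. Preliminaries

Write $X=(x,y)\in\mathbb R^{N-m}\times\mathbb R^m$, $r=|x|$, and $d=\operatorname{dist}(\cdot,C)$. The *axis* of $C$ is $\{0\}\times\mathbb R^m$, with orthonormal basis $e_1,\dots,e_m$. The singular set of $C$ is denoted by $\Sigma$.

For an $n$-plane $P$, usually a tangent plane of $E$ or $C$, let $z^\perp$ be the component of $z$ normal to $P$. Put
$$t^2=\sum_{j=1}^m|e_j^\perp|^2 .$$
Integrals are over $E$ with respect to $\mathcal H^n$ unless otherwise indicated. Throughout, $\kappa$ is small, and the constant $K$ may change from line to line.

We use the following known facts.

**(F1)** $E$ is rectifiable, and $K^{-1}\rho^n\le\mathcal H^n(E\cap B_\rho(X))\le K\rho^n$ if $X\in E$, $B_{2\rho}(X)\subset U$ and $\kappa\rho^\alpha$ is small. If $\kappa_k\to0$, then $\kappa_k$-minimal sets subconverge, locally in Hausdorff distance and as measures, to a possibly empty minimal set [D1, §2 and Lemmas 3.3, 3.12, 4.7].

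**(F2)** Where that limit is a plane, the sets are eventually graphs over it on compact subsets, and the graphing functions tend to $0$ in $C^1$ [A, Ch. IV].

**(F3)** Density ratios are almost monotone, and blow-ups are minimal cones. For minimal sets the ratios are monotone, and are constant only for cones [D1, §§5–7]. If $F\times\mathbb R^m$ is minimal, so is $F$ [D1, Prop. 8.3].

**(F4)** Nonempty entire one-dimensional minimal sets are lines or copies of $\mathbf Y$ [D1, Thm. 10.1]. Two-dimensional minimal cones in $\mathbb R^3$ are congruent to model cones, and two-dimensional minimal sets in $\mathbb R^3$ are locally $C^{1,\beta}$ images of them [T]. Their sheets are smooth up to the triple curves [KNS].

By the constancy theorem and the balancing of conormals, a nonempty minimal subset of $C$ in a ball centred at $0$ is all of $C$ in that ball. So (F1) gives:

**(F5)** Under the hypotheses of Theorem 1, $E$ tends to $C$ locally in Hausdorff distance in $B_1$ as $\varepsilon\to0$.

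Let $\Phi$ be a diffeomorphism and $Z$ a $C^1$ vector field, both supported in a fixed compact ball in $U$. Then
$$\int(J_\Phi-1)\ge-K\kappa^2,\qquad \Big|\int\operatorname{div}_EZ\Big|\le K\kappa\operatorname{Lip}(Z),\tag{1}$$
where $J_\Phi$ is the tangential Jacobian. The second inequality follows from the first by taking $\Phi=\mathrm{id}\pm\kappa Z/\operatorname{Lip}(Z)$.

We also need two elementary observations.

**Covering.** There is $c>0$ such that every $X$ with $r>0$ satisfies one of the following.

- (a) $d(X)\ge2cr$.
- (b) $B_{cr}(X)\subset B_{s/2}(X')$ for some $X'$ and some $s\le r/20$, and in $B_{2s}(X')$ the cone $C$ agrees with a rotated model cone $C'$ of lower type. The axis of $C'$ contains $X'$ and the axis of $C$.

This follows from compactness of $\{r=1,\ y=0\}$, scaling and translation.

**Gluing.** Suppose that $C^1$ maps $\Psi_i:B_i\to\mathbb R^N$ have differentials close to $I$ and satisfy $E\cap B_i=\Psi_i^{-1}(C)$. Every $\Psi_i$ sends a given local sheet of $E$ into the same face of $C$, namely the face whose plane is close to the tangent planes of the sheet. Open and closed faces are convex. So for a subordinate partition of unity, $\Psi=\sum\chi_i\Psi_i$ sends regular points of $E$ into open faces and singular points into $\Sigma$. If $D\Psi$ is close to $I$, then $\Psi(E)$ is relatively open in each open face.

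**Plan.** We argue by induction on $\ell$, in all dimensions at once. For $E$ that is $\kappa$-minimal in $B_1$, put $\mathcal E=\int_{B_1}d^2+\kappa$. For each $\ell$ we prove, in this order,
$$\int_{B_{1/2}}\big(t^2+|x^\perp|^2\big)\le K\mathcal E,\tag{I$_\ell$}$$
$$\int_{B_{1/2}\cap\{r<\delta\}}d^2\le K\delta^{1/2}\mathcal E\qquad(\ell\ge1),\tag{II$_\ell$}$$
and Theorem 1. By covering, $B_{1/2}$ can be replaced in these estimates by any fixed $B_s$ with $s<1$.

## 3. Instability of surfaces asymptotic to $\mathbf T$

A *$\mathbf Y$-surface* is a closed set $F\subset\mathbb R^3$ that is locally either a smooth minimal surface or three smooth minimal sheets meeting at $120^\circ$ along a curve.

Let $\Gamma$ be the junction set, with unit tangent $\eta$ and curvature vector $H_\Gamma$. Let $\tau_i$ be the outer conormals of the three sheets, so that $\sum\tau_i=0$. Put $\nu_i=\eta\times\tau_i$ and $k_i=-H_\Gamma\cdot\tau_i$. A normal field $\phi\nu$ is *compatible* if $\sum\phi_i=0$ on $\Gamma$.

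For compactly supported compatible fields, the second variation of area is [Wa, Thm. 3.2]
$$Q(\phi)=\int_F\big(|\nabla\phi|^2-|A|^2\phi^2\big)+\sum_i\int_\Gamma k_i\phi_i^2 .$$
The formula is local and is unchanged under $(\phi,\nu)\mapsto(-\phi,-\nu)$, so orientability is not needed. We call $F$ *stable* if $Q\ge0$.

**Theorem 4.** Let $F$ be a $\mathbf Y$-surface. Suppose that, outside compact sets, $F=\Xi(\mathbf T)$ for a homeomorphism $\Xi$ that is $C^1$ on each closed face and satisfies $|D\Xi-I|=O(r^{-\mu})$ with $\mu>1$. Then $F$ is not stable.

*Proof.* Let $\mathbf G=\mathbf T\cap S^2$. This is a complete graph on four vertices $p_1,\dots,p_4$. Let $s$ denote the angular coordinate on each face of $\mathbf T$. The one-manifold $\Gamma$ has four ends. Label them so that one junction curve joins end 1 to end 2, and another joins end 3 to end 4.

**Step 1: a closed form.** Cut $F$ off along a large copy of $\mathbf G$, and triangulate the compact part. Suppose the triangle $234$ bounds a real 2-chain. The coefficients of this chain on the three sheets are locally constant along the curve from 1 to 2. They vanish at vertex 1, because the triangle contains no edge at that vertex. They do not all vanish at vertex 2. This is a contradiction.

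Hence $H^1(F;\mathbb R)\to H^1(\mathbf G;\mathbb R)$ is nonzero. Each class on $\mathbf G$ is represented by a form $c_{ij}\,ds$ in which the outgoing constants $c_{ij}$ sum to zero at every vertex. So there is a one-form $\omega_0$ on $F$, locally the differential of a Lipschitz function, whose pull-back near infinity is $c_{ij}\,ds$ with $(c_{ij})\ne0$.

**Step 2: a harmonic form.** For compactly supported Lipschitz $u$,
$$\Big|\int_F\langle\omega_0,du\rangle\Big|\le K\|du\|_{L^2}.$$
Indeed, in the metric of $\mathbf T$ the integral over each large copy of $\mathbf G$ vanishes by the vertex condition. The change of metric contributes $O(r^{-1-\mu})|du|$, and $r^{-1-\mu}$ is square integrable at infinity.

By the Riesz theorem there is $\beta$ in the $L^2$ closure of these $du$ such that $\omega=\omega_0+\beta$ is orthogonal to all of them. Locally $\omega=du$, where $u$ is harmonic on each sheet, has equal traces on $\Gamma$, and has zero total conormal derivative. Tangential difference quotients show that $u$ is smooth up to $\Gamma$. Thus $p=\omega(\eta)$ is the same on all three sheets, and the functions $q_i=\omega(\tau_i)$ sum to zero. Also,
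$$\int_{F\cap B_R}|\omega|^2=O(\log R).$$

**Step 3: cancellation at the junction.** Identify $\omega$ with a tangent field, and put $V=\nu\times\omega$. On $\Gamma$ we have $V_i=p\tau_i-q_i\eta$, so $\sum V_i=0$. Hence the three Euclidean components $V^j$ define compatible normal fields $V^j\nu$.

Since $A^2=\frac12|A|^2I$, Bochner's formula gives
$$|dV|^2-|A|^2|V|^2=|\nabla\omega|^2-\tfrac12|A|^2|\omega|^2=\tfrac12\Delta|\omega|^2 .$$
Let primes denote derivatives along $\Gamma$. The tensor $\nabla\omega$ is symmetric and trace-free, so
$$\nabla\omega(\tau_i,\eta)=q_i'-k_ip,\qquad \nabla\omega(\tau_i,\tau_i)=-p'-k_iq_i .$$
Consequently
$$\sum_i\Big(\tfrac12\partial_{\tau_i}|\omega|^2+k_i|\omega|^2\Big)=\sum_i(pq_i'-p'q_i)=0 .$$
Integrating by parts, we obtain for every $\zeta\in C_c^\infty(\mathbb R^3)$
$$\sum_{j=1}^3Q(\zeta V^j)=\int_F|\nabla\zeta|^2|\omega|^2.\tag{2}$$

**Step 4: rigidity.** Suppose $Q\ge0$. For standard cutoffs at scale $R\to\infty$, the right side of (2) tends to zero. The Cauchy–Schwarz inequality for $Q$ then gives $\Delta V+|A|^2V=0$ on $F\setminus\Gamma$.

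The normal part of this equation is $\langle A,\nabla V\rangle=0$. Trace-free symmetric tensors on a surface form a two-dimensional space, so $\nabla\omega=fA$ for some function $f$ wherever $A\ne0$.

We use the convention $d\nu=-A$. The vector $b=\omega+f\nu$ then satisfies $db=\sigma\otimes\nu$ for some one-form $\sigma$. Differentiating gives $\sigma\wedge d\nu=0$, and so $\sigma=0$ because $A$ is invertible. On a nonflat component of $F\setminus\Gamma$ the zeros of $A$ are isolated. On such a component, therefore, $\omega=b\cdot dX$ with $b$ constant. (This rigidity statement is due to Ros [R].)

The component containing the end $13$ is not flat. Otherwise its plane would contain the whole junction curve from end 1 to end 2, and hence the three independent directions $p_1,p_2,p_3$.

Since $\beta\in L^2$ and $\mu>1$, it follows that on the sector $13$ the form $c_{13}\,ds$ differs from a constant form by an $L^2$ form. As $|ds|=1/r$, the constant form vanishes, and then $c_{13}=0$. In the same way $c_{14}=c_{23}=c_{24}=0$. The vertex conditions now give $c_{12}=c_{34}=0$, a contradiction. ∎

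## 4. The tilt estimate

For $\ell=0$, apply (1) to $Z=\zeta^2x$, where $\zeta$ is a cutoff. Here $\operatorname{div}_Ex=t^2$, and the tangential part of $x$ has length at most $rt$. Thus
$$\int\zeta^2t^2\le K\int\zeta\, d\,t+K\kappa,$$
and (I$_0$) follows.

Now let $\ell\ge1$. We first claim that
$$\int_{B_{7/8}}\big(r^2t^2+|x^\perp|^2\big)\le K\mathcal E.\tag{3}$$
On a ball of kind (a) the integrand is at most $Kd^2$. On a ball of kind (b), let $t'$ and $x'$ be the tilt and the transverse coordinate for $C'$. Then $t\le t'$ and $|x^\perp|\le|x'^\perp|+rt'$. The lower-type estimate bounds the integral over this ball by
$$K\int_{B_s(X')}d^2+K\kappa s^{n+2}.$$
Summing over a Whitney cover proves (3), since there are $O(s^{-m})$ balls at each dyadic scale $s$.

If $m=0$, this proves (I$_\ell$). For $m\ge1$, the next lemma completes the proof.

**Lemma 5.** We have
$$\int_{B_{1/2}}t^2\le K\Lambda,\qquad\text{where}\quad \Lambda=\int_{B_{7/8}}\big(r^2t^2+|x^\perp|^2\big)+\kappa .$$

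*Proof.* **The competitor.** Put $L=4\cdot33^m$. Let $g$ be the time-one map of a smooth field $G$, compactly supported in $B^m_{1/2}$, such that $g(y)=Ly$ for $|y|\le1/(4L)$. Choose a smooth function $h>0$ with
$$h\,\|(Dg)^{-1}\|\le1,\qquad h=L\ \text{ on }B^m_{1/(8L)},\qquad h=1\ \text{ outside }B^m_{1/2}.$$
Let $\chi(r)$ be a cutoff equal to 1 near $0$ and to 0 for $r\ge1/4$. Let $\Phi$ be the time-one map of $(\chi\log h\cdot x,\,0)$, followed by the time-one map of $(0,\chi G)$.

The map $\Phi$ is supported in $B_{3/4}$, commutes with orthogonal maps of the $x$ variable, and preserves $C$. For some $\delta>0$,
$$\Phi(x,y)=(h(y)x,\,g(y))\qquad\text{when } r\le\delta.$$

**Subtracting a first variation.** Put $H=\mathbb Rx\oplus\mathbb R^m$. On $n$-planes $P\supset H$, the Jacobian $J_\Phi$ is a function $J_0(r,y)$ independent of $P$. Since $\Phi(C)=C$,
$$\iint(J_0-1)\,r^{\ell-1}\,dr\,dy=0 .$$
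For such planes, and for fields $Z=(z_0(r,y)\,x/r,\ z_1(r,y))$,
$$\operatorname{div}_PZ=r^{1-\ell}\operatorname{div}_{(r,y)}\big(r^{\ell-1}(z_0,z_1)\big).$$

Near the axis, $J_0-1$ equals $f(y):=h^\ell\det Dg-1$. So the function $J_0-1-\operatorname{div}_P(\chi fx/\ell)$ has compact support in the open half-ball $\{r>0,\ r^2+|y|^2<9/16\}$, and its weighted integral is zero. It is therefore the weighted divergence of a field compactly supported in that half-ball.

After decreasing $\delta$, we obtain a smooth field $Z$ of the above form, supported in $B_{3/4}$, such that $Z=fx/\ell$ for $r\le\delta$ and
$$D(X,P):=J_\Phi-1-\operatorname{div}_PZ$$
vanishes whenever $P\supset H$. By (1),
$$\int D\ge-K\kappa.\tag{4}$$

**Away from the axis.** Reflection in $H$ commutes with $D\Phi$ and $DZ$, so it preserves $D(X,\cdot)$. In the Grassmannian, this reflection fixes the submanifold $\{P\supset H\}$ and reverses its normal directions. Hence $D$ vanishes to second order on that submanifold:
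$$|D|\le K\big(t^2+|x^\perp|^2\big)\qquad\text{for } r\ge\delta.$$

**Near the axis.** Let $r<\delta$, and let $\nu=(\nu_x,\nu_y)$ be a unit normal to $P$. Then
$$h\,(D\Phi)^{-T}\nu=\Big(\nu_x,\ (Dg)^{-T}\big(h\nu_y-(x\cdot\nu)\nabla h\big)\Big).$$
By the choice of $h$, this vector has length at most $1+K(t|x^\perp|+|x^\perp|^2)$. Now $J_\Phi$ equals $\det D\Phi$ times the Jacobian of $(D\Phi)^{-T}$ on $P^\perp$. So Hadamard's inequality gives
$$J_\Phi\le1+f+K\big(t|x^\perp|+|x^\perp|^2\big).$$
On the other hand,
$$\operatorname{div}_PZ=f+\frac f\ell\,t^2-\frac1\ell\,x^\perp\cdot(\nabla f)^\perp .$$
By Young's inequality,
$$D\le-\frac{h^\ell\det Dg-2}{\ell}\,t^2+K|x^\perp|^2 .$$

The function $h^\ell\det Dg$ is positive, and it equals $L^n$ on $B^m_{1/(8L)}$. Inserting the two bounds for $D$ in (4) gives
$$L^n\int_{B_{1/(8L)}}t^2\le2\int_{B_1}t^2+K\int_{B_1}\big(r^2t^2+|x^\perp|^2\big)+K\kappa.\tag{5}$$

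**Absorption.** Let $\frac12\le s<s'\le\frac78$ and $\rho=s'-s$. Take a maximal $\rho/(16L)$-separated set of points on the axis in $B_s$. The balls of radius $\rho/(8L)$ about these points cover $B_s\cap\{r<\rho/(16L)\}$. The balls of radius $\rho$ overlap at most $(33L)^m$ times.

Rescale (5) to these balls and sum. On the rest of $B_s$, use $t^2\le K\rho^{-2}r^2t^2$. Since $2(33L)^mL^{-n}\le\frac12$, we get
$$\int_{B_s}t^2\le\frac12\int_{B_{s'}}t^2+K(s'-s)^{-m-2}\Lambda .$$
Iterating along radii whose gaps decrease geometrically, with ratio close to 1, proves the lemma. ∎

## 5. Blow-ups

Let $E_k$ be $\kappa_k$-minimal in a ball $B$ centred at $0$. Suppose that
$$E_k\to C,\qquad \int_{E_k\cap B}d^2+\kappa_k\le K\varepsilon_k^2,\qquad\varepsilon_k\to0 .$$
By (F2), on compact subsets of the open faces, $E_k$ is the graph of a normal field $u_k$. By (I$_0$), a subsequence of $u_k/\varepsilon_k$ converges there weakly in $H^1$ and strongly in $L^2$. We call its limit $v\in L^2(C\cap B)$ a *blow-up*.

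Call $Z\in C_c^\infty(B;\mathbb R^N)$ *admissible* if every $X_0\in\Sigma$ has a neighbourhood in which $\operatorname{div}_PZ=0$ for all $n$-planes $P\supset H$. Here $H$ is the axis of the tangent cone of $C$ at $X_0$.

**Lemma 6.** For admissible $Z$ we have $\int_Cv\cdot\Delta Z=0$, where $\Delta$ is the Laplacian on the faces.

*Proof.* Let $S$ be the symmetric part of $DZ$. Near $X_0$, admissibility has two consequences. First, $S$ restricted to $H^\perp$ is a multiple of the identity. Second, $|\operatorname{div}_PZ|$ is at most $K$ times the tilt of $P$ relative to $H$.

By (I$_j$) for $j\le\ell$, by (F1), and by Cauchy–Schwarz, the integral of $|\operatorname{div}_{E_k}Z|$ over the $3\delta$-neighbourhood of $\Sigma$ is therefore at most $K\delta^{1/2}\varepsilon_k$ for large $k$.

Let $\chi_\delta$ be a Lipschitz function of $\operatorname{dist}(\cdot,\Sigma)$ on $C$, equal to 0 below $\delta$ and to 1 above $2\delta$. On a face with plane $P_0$ and orthonormal basis $\epsilon_i$, the first-variation integrand of the graph of $u$ is
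$$\operatorname{div}_{P_0}Z+D(\operatorname{div}_{P_0}Z)[u]+2\sum_iS(\partial_iu,\epsilon_i)+O(|u|^2+|\nabla u|^2).$$

Multiply by $\chi_\delta$ and integrate over $C$. For small $\delta$ the first term gives zero, since $C$ is stationary and $\operatorname{div}_CZ=0$ near $\Sigma$. After integration by parts, the two linear terms give
$$-\int_C\chi_\delta\,u\cdot\Delta Z-2\int_CS(u,\nabla\chi_\delta).$$
The last integrand vanishes, because $u$ and $\nabla\chi_\delta$ are orthogonal vectors in $H^\perp$. Now use (1), divide by $\varepsilon_k$, let $k\to\infty$, and then let $\delta\to0$. ∎

In particular, $v$ is harmonic on the open faces.

**The junction conditions.** Near a triple-junction point, use coordinates $(x',y')$ in which $C=\mathbf Y\times\mathbb R^{n-1}$, with ray directions $p_1,p_2,p_3$. Regard $v=(v_1,v_2,v_3)$ as a function of $(r',y')$ with values in the direct sum of the three normal spaces.

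Let $\mathcal V$ be the subspace of triples obtained by projecting a single vector $b$ onto the three normal spaces. Its orthogonal complement is
$$\mathcal V^\perp=\Big\{(w_i):\sum w_i=0\Big\}=\big\{(\Omega p_i):\Omega\text{ skew on the }x'\text{-space}\big\}.$$

The transverse fields $Z=\zeta(y')V(x')$ with $V=b+\Omega x'$ near $x'=0$ are admissible. Their normal parts give all products $\zeta(y')\varphi(r')$ such that $\varphi=\varphi_0+r'\varphi_1$ near $0$, with $\varphi_0\in\mathcal V$ and $\varphi_1\in\mathcal V^\perp$. Sums of such products are $H^2$-dense among test functions whose $\mathcal V$-part is even and whose $\mathcal V^\perp$-part is odd in $r'$.

By Lemma 6 and Weyl's lemma, **the even extension of the $\mathcal V$-part of $v$ and the odd extension of its $\mathcal V^\perp$-part are harmonic**. So $v$ is smooth up to the triple junctions, and there it satisfies
$$v\in\mathcal V,\qquad\partial_{r'}v\in\mathcal V^\perp.\tag{6}$$

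**Lemma 7.** Consider the nonnegative self-adjoint operator $-d^2/ds^2$ on normal fields of $\mathbf T$ along $\mathbf G$, with conditions (6) at the vertices. Its eigenvalues $\lambda^2$ satisfy $\lambda=0$, $\lambda=1$, or $\lambda^2>5/2$. The eigenfields with $\lambda=0$ are the fields $b^\perp$. Those with $\lambda=1$ are the fields $(\Omega x)^\perp$ with $\Omega$ skew.

*Proof.* The arcs have length $s_0=\arccos(-1/3)$, and $\pi/s_0>1.6$. So it suffices to consider $\lambda<\pi/s_0$.

For a component orthogonal to $\mathbb R^3$, condition (6) says that the function is continuous and that its outgoing derivatives sum to zero. If $\lambda=0$, the function is constant. If $\lambda>0$, it is determined by its vertex values. These form an eigenvector, with eigenvalue $\cos\lambda s_0$, of the operator that averages over neighbours. That operator has eigenvalues $1,-\frac13,-\frac13,-\frac13$. So $\lambda=1$, and the eigenfunctions are the linear functions.

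Write the component in $\mathbb R^3$ as $\phi\,(x\times\dot x)$. With the arcs oriented away from a vertex, (6) says that $\sum\phi_i=0$ and that the $\phi_i'$ agree. For $\lambda>0$, the map $\phi\mapsto\phi'$ is injective into the eigenspace just described. So $\lambda=1$, and the rotations fill this eigenspace, which has dimension at most three. For $\lambda=0$ we get the three-dimensional cycle space of $\mathbf G$, which the translations fill. ∎

**Lemma 8.** Let $v$ be a blow-up in $B_1$ with $\int_C|v|^2\le1$. There is a Killing field $\mathcal K$, with $|\mathcal K|\le K$ on $B_1$, such that
$$\int_{C\cap B_\rho}|v-\mathcal K^\perp|^2\le K\rho^{n+3}\qquad\text{for }\rho\le\tfrac14 .$$

*Proof.* The normal parts of Killing fields are the fields $(b+\Omega x+My)^\perp$, with $\Omega$ skew and $M$ linear. For $\ell=0,1$, the first-order Taylor polynomial of the harmonic extensions above has this form, and the lemma follows.

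Let $\ell=2$. Expand $v$ in the eigenfields of Lemma 7. Each coefficient $v_\lambda(r,y)$ satisfies
$$\Delta_*v_\lambda=\lambda^2r^{-2}v_\lambda,\qquad \Delta_*=\partial_r^2+r^{-1}\partial_r+\Delta_y .$$
We regard $v_\lambda$ as a rotationally symmetric $L^2$ function on the unit ball of $\mathbb R^2\times\mathbb R^m$.

We use the following remark. If $u\in L^2$ is harmonic for $r>0$, then $\int u\Delta\varphi=0$ for every test function $\varphi$ that vanishes on the axis. Indeed, cutting $\varphi$ off at $r\sim\delta$ costs at most $K\|u\|_{L^2(r<2\delta)}$. So $u$ is harmonic across the axis provided that
$$\int u\,\Delta\big(\zeta(y)\psi(r)\big)=0\tag{7}$$
for all test functions $\zeta\psi$ with $\psi=1$ near $0$.

*The modes $\lambda=1$.* The function $u=v_1\cos\vartheta$, where $\vartheta$ is the polar angle in $\mathbb R^2$, satisfies (7) by symmetry. Hence $v_1=c_1r+O(|X|^2)$.

*The modes $\lambda=0$.* Fix $b\in\mathbb R^{N-m}$. Near each singular ray $\mathbb R_+p$ of $\mathbf T$, put
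$$V=\psi(z)\,b-\psi'(z)(b\cdot p)(x-zp),\qquad z=x\cdot p .$$
Patch these fields to $\psi(r)b$ by an angular partition of unity. Then $V=b$ near $0$, and $Z=\zeta(y)V$ is admissible.

The field $Z^\perp-\zeta\psi(r)b^\perp$ is supported away from the axis and vanishes to second order on $\Sigma$. So Green's formula and Lemma 6 give
$$\int_Cv\cdot\Delta\big(\zeta\psi(r)b^\perp\big)=0 .$$
This is (7) for $v_0$. Hence $v_0$ equals an affine function of $y$ plus $O(|X|^2)$.

The leading terms of these two families of modes form $\mathcal K^\perp$.

*The remaining modes.* Let $w(r,y)$ be the $L^2(\mathbf G)$ norm of their sum. Lemma 7 gives $\Delta_*w\ge\frac52r^{-2}w$ weakly for $r>0$. Thus
$$\tfrac52\int\varphi^2w^2r^{-2}\le\int|\nabla\varphi|^2w^2$$
for Lipschitz test functions $\varphi$ supported away from the axis.

Take $\varphi=\zeta\min\{(r-\delta')_+/\delta,\,1\}$, where $\zeta$ is a cutoff, and let $\delta'\to0$. The limit function satisfies $|\nabla\varphi|^2\le2\varphi^2r^{-2}+2|\nabla\zeta|^2$. Absorbing the first term and letting $\delta\to0$ gives $w/r\in L^2_{\rm loc}$. A cutoff at $r\sim\delta$ then shows that $w$ is subharmonic across the axis. Hence $w\le K$ on $B_{3/4}$.

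Let $|y_0|\le\frac14$ and $\delta>0$. On $B_{1/4}(0,y_0)$, the function
$$K'\Big(r^{3/2}+\frac{|y-y_0|^2}{8(m+1)}\Big)+\frac\delta r$$
is a supersolution of $\Delta_*-\frac52r^{-2}$. For a suitable $K'$, it dominates $w$ on the boundary and near the axis. The maximum principle, followed by $\delta\to0$, gives $w(r,y_0)\le K'r^{3/2}$. This proves the lemma. ∎

## 6. The excess does not concentrate

In this section $\ell\ge1$.

**Lemma 9.** Let $F$ be a nonempty $\ell$-dimensional minimal set in all of $\mathbb R^{N-m}$. Suppose that
$$\int_{F\cap B_R}\operatorname{dist}(\cdot,C_0)^2\le KR^{1/2}\qquad\text{for all }R\ge1 .$$
Then $F=C_0$.

*Proof.* For $\ell=1$, (F4) says that $F$ is a line or a copy of $\mathbf Y$. The bound forces each of its rays to lie eventually in a ray of $\mathbf Y$. So $F=\mathbf Y$.

Let $\ell=2$. By (F5), every blow-down of $F$ is $\mathbf T$. Apply Theorem 1 for lower types on the covering balls at large distance $r$, where $\varepsilon\le Kr^{-7/4}$. Gluing gives a diffeomorphism $\Psi$ near infinity with
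$$|\Psi-\mathrm{id}|+r\,|D\Psi-I|\le Kr^{-3/4}.$$
Outside a large ball, $\Psi(F)$ is nonempty, open and closed in each open face of $\mathbf T$. So $\Psi$ maps $F$ onto $\mathbf T$ outside compact sets.

In particular, $\operatorname{dist}(\cdot,\mathbf T)\to0$ at infinity on $F$. The convex hull property of stationary varifolds [S1, §19] gives $F\subset\mathbb R^3$, and $F$ is minimal there.

If $F$ had no tetrahedral point, it would be a stable $\mathbf Y$-surface by (F4). This contradicts Theorem 4 with $\mu=7/4$. So $F$ has a point whose density equals the density at infinity. By (F3), $F$ is a translate of $\mathbf T$. The decay at infinity shows that the translation is zero. ∎

**Lemma 10.** If $E$ is $\kappa$-minimal in $B_2$, then
$$M:=\sup_{\rho\le1}\rho^{-m-1/2}\int_{B_\rho}d^2\le K\Lambda,\qquad \Lambda:=\int_{B_1}d^2+\kappa+\sup_{\rho\le1}\rho^{1-m}\int_{B_\rho}t^2 .$$

*Proof.* By (F1), $M$ is finite. Suppose that $M_k/\Lambda_k\to\infty$ along a sequence of sets. Choose radii $\rho_k$ that attain at least half of the supremum. Then $\rho_k\to0$.

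Dilate by $1/\rho_k$, call the resulting sets $E_k$, and put $\varepsilon_k^2=M_k\rho_k^{-\ell-3/2}$. For each fixed $R>0$ and large $k$,
$$\int_{E_k\cap B_R}d^2\le\varepsilon_k^2R^{m+1/2},\qquad \int_{E_k\cap B_1}d^2\ge\tfrac12\varepsilon_k^2,\qquad \int_{E_k\cap B_R}t^2+\kappa_k=o(\varepsilon_k^2).\tag{8}$$
The second inequality shows that $\varepsilon_k$ is bounded.

Along a subsequence, $E_k$ converges to a nonempty entire minimal set $E_\infty$. The measures $\varepsilon_k^{-2}d^2\,\mathcal H^n\llcorner E_k$ converge to a measure $\sigma\ne0$.

Apply (1) to $Z=\varphi\,d^2e_j$, where $\varphi$ is a test function. (Mollify $d^2$ in $x$ and pass to the limit.) This gives
$$\Big|\int_{E_k}d^2\,\partial_{y_j}\varphi\Big|\le K\int_{E_k\cap\operatorname{spt}\varphi}d\,t+K\kappa_k=o(\varepsilon_k^2).$$
So $\sigma=\sigma_0\times dy$. By (8), $\sigma_0(B_R)\le KR^{1/2}$ for every $R>0$. In particular, $\sigma$ gives no mass to the axis.

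*Case 1: $\varepsilon_k$ has a positive limit.* The same computation with $Z=\varphi e_j$ shows that $E_\infty=F\times\mathbb R^m$. By (F3) and Lemma 9, $F=C_0$. Then $\sigma=0$, a contradiction.

*Case 2: $\varepsilon_k\to0$.* Then $E_\infty=C$, and we obtain a blow-up $v$ on all of $C$. By (8), $v$ is independent of $y$. When $\ell=2$, (II$_1$) shows that $\sigma$ gives no mass to the triple junctions. So for both values of $\ell$,
$$\sigma=|v|^2\,\mathcal H^n\llcorner C,\qquad \int_{C_0\cap B_R}|v|^2\le KR^{1/2}\quad\text{for all }R>0 .$$

If $\ell=1$, then $v$ is affine on each ray, so the bound forces $v=0$. If $\ell=2$, Lemma 7 shows that each coefficient of $v$ has the form $c_1+c_2\log r$, or $c_1r^\lambda+c_2r^{-\lambda}$ with $\lambda\ge1$. The bound at infinity and square integrability at $0$ force all these constants to vanish. Again $\sigma=0$, a contradiction. ∎

*Proof of (II$_\ell$).* We may assume that $\delta$ is small. For $m=0$, the estimate is Lemma 10 after rescaling.

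For $m\ge1$, apply Lemma 10 at scale $1/16$ about each point $(0,z)$ with $|z|\le5/8$. This gives
$$\delta^{-m-1/2}\int_{B_{2\delta}(0,z)}d^2\le K\mathcal E+K\int_{B_{3/4}}t^2\,|y-z|^{1-m}.$$
Integrate in $z$. The kernel $|y-z|^{1-m}$ is locally integrable on $\mathbb R^m$, so by (I$_\ell$) the right side integrates to at most $K\mathcal E$. The left side integrates to at least
$$K^{-1}\delta^{-1/2}\int_{B_{1/2}\cap\{r<\delta\}}d^2 .\qquad∎$$

## 7. Proof of Theorem 1

**Step 1: decay at one scale.** We claim that there is $\theta\in(0,\frac18)$, with $\theta^\alpha\le\frac12\theta^{2\gamma}$, such that the following holds when $\varepsilon_0$ is small. There is a rigid motion $q$, with $|q-\mathrm{id}|\le K\varepsilon$ on $B_1$, for which
$$\int_{B_{2\theta}}\operatorname{dist}(\cdot,qC)^2\le\tfrac12\theta^{n+2+2\gamma}\varepsilon^2.\tag{9}$$

Suppose this fails along a sequence with $\varepsilon_k\to0$. Let $v$ be a blow-up, let $\mathcal K$ be given by Lemma 8, and put $q_k=\exp(\varepsilon_k\mathcal K)$.

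We have $\operatorname{dist}(\cdot,q_kC)\le d+K\varepsilon_k$. So by (II$_j$) for $j\le\ell$ and by (F1), a small neighbourhood of $\Sigma$ contributes an arbitrarily small multiple of $\varepsilon_k^2$ to the integral. Away from $\Sigma$, the convergence to $v$ is strong in $L^2$. Hence
$$\limsup_k\,\varepsilon_k^{-2}\int_{E_k\cap B_{2\theta}}\operatorname{dist}(\cdot,q_kC)^2\le K\theta^{n+3}.$$
Here $K$ does not depend on $\theta$, and $2\gamma\le\frac12$. For small $\theta$ this is a contradiction, which proves (9).

**Step 2: iteration.** Fix $|y|\le3/4$ and start with the ball $B_{1/4}(0,y)$. Apply (9) repeatedly. At each step, recentre at the point of the new axis whose second coordinate is $y$. By (F5), $E$ meets each new half-ball. The choice of $\theta$ takes care of the term $\kappa$.

At step $j$, the centre moves by at most $K\varepsilon\theta^{j(1+\gamma)}$ and the cone rotates by at most $K\varepsilon\theta^{j\gamma}$. In the limit we obtain
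$$X_y=(\xi(y),y)\in E,\qquad C_y=X_y+Q_yC,\qquad |\xi(y)|+|Q_y-I|\le K\varepsilon,$$
where $Q_y$ is a rotation. For all $\rho>0$,
$$\int_{B_\rho(X_y)\cap B_{9/10}}\operatorname{dist}(\cdot,C_y)^2\le K\varepsilon^2\rho^{n+2+2\gamma}.\tag{10}$$
By (F5), $E$ and $C_y$ are within Hausdorff distance $o(1)\rho$ of each other in this region. Here $o(1)\to0$ as $\varepsilon_0\to0$, uniformly in $y$ and $\rho$.

The rotation $Q_y$ is determined only up to symmetries of $C$. The tuple of face planes of $C$ has a compact orbit under $SO(N)$, and we choose $Q_y$ by a smooth local section over this orbit. Then $Q_y$ is a Lipschitz function of the directions of the face planes of $C_y$.

Let $a_y(X)$ be the $x$-component of $Q_y^{-1}(X-X_y)$, so that $C_y=a_y^{-1}(C_0)$.

**Step 3: comparing nearby cones.** Put $R=|X_y-X_{y'}|$. By (F2), $E\cap B_{2R}(X_y)$ contains a small $C^1$ graph over a disc of radius comparable to $R$ in each face of $C_y$. Apply (10), for both $y$ and $y'$, on these graphs. It follows that corresponding face planes of $C_y$ and $C_{y'}$ differ by at most $K\varepsilon R^{1+\gamma}$ in this ball. The axis is the intersection of the face planes, so
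$$|Q_y-Q_{y'}|\le K\varepsilon R^\gamma,\qquad |a_y(X_{y'})|\le K\varepsilon R^{1+\gamma}.\tag{11}$$
In particular, $\xi$ is $K\varepsilon$-Lipschitz. Let $S$ be its graph.

**Step 4: the map.** Let $X=(x,y)\in B_{5/8}\setminus S$, and put $\rho=|a_y(X)|$. This is comparable to $\operatorname{dist}(X,S)$. Apply the covering alternative to $C_y$ at $X$.

In case (a), the ball $B_{c\rho}(X)$ misses both $C_y$ and $E$. We put $\psi_X=a_y$.

In case (b), estimate (10) and the bound $\kappa\rho^\alpha\le\varepsilon^2\rho^{2\gamma}$ allow us to apply Theorem 1 for the lower type, with $K\varepsilon\rho^\gamma$ in place of $\varepsilon$. We let $\psi_X$ be the resulting diffeomorphism followed by $a_y$.

In both cases, on $B_{c\rho}(X)$ we have $E=\psi_X^{-1}(C_0)$ and
$$|\psi_X-a_y|+\rho\,|D\psi_X-Da_y|+\rho^{1+\gamma}[D\psi_X]_\gamma\le K\varepsilon\rho^{1+\gamma}.\tag{12}$$

Take a Whitney partition of unity $\{\chi_i\}$ subordinate to such balls. Define
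$$\psi=\sum_i\chi_i\psi_{X_i}\ \text{ off }S,\qquad\psi=0\ \text{ on }S,\qquad\Psi=(\psi,y).$$
By (11), the map $\psi$ also satisfies (12) on each ball. Hence $\psi$ is differentiable on $S$, with $D\psi(X_y)=Da_y$.

For two points in a common Whitney ball, (12) gives the Hölder bound on $D\psi$. For any other pair, compare each point with its nearby point of $S$ by (12), and compare those two points of $S$ by (11). This proves
$$\|\Psi-\mathrm{id}\|_{C^{1,\gamma}}\le K\varepsilon .$$
In particular, $\Psi$ is a diffeomorphism onto its image.

If $\ell=0$, only case (a) occurs, so $E=S=\Psi^{-1}(C)$ in $B_{1/2}$.

If $\ell\ge1$, the gluing observation gives $\Psi(E)\subset C$. It also shows that $\Psi(E)$ is relatively open in the intersection of each open face with $B_{9/16}$. This intersection is connected, and $\Psi(E)$ is nonempty and relatively closed in it. So $\Psi(E)\supset C\cap B_{9/16}$. Injectivity now gives $E=\Psi^{-1}(C)$ in $B_{1/2}$.

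This completes the induction and the proof of Theorem 1. ∎

## 8. Proofs of the corollaries

*Proof of Corollary 2.* Let $E_\ell$ be the set of points at which some tangent cone is congruent to the model cone of type $\ell$. Let $E_*$ be the rest of $E$.

At a point of $E_\ell$, Theorem 1 applies at a small scale. This gives the local description and the uniqueness of the tangent cone.

By (F3) and (F4), a minimal cone in $\mathbb R^{n+1}$ that is invariant along an $(n-2)$-dimensional subspace is congruent to a model cone. This has two consequences. First, $E_0\cup E_1\cup E_2$ is relatively open, because the local description shows that all nearby tangent cones have such an invariance. Second, no tangent cone at a point of $E_*$ has such an invariance.

Almgren's stratification theorem (see [W2]) applies by (F1) and (F3). It states that the set of points where no tangent cone is invariant along a $(j+1)$-dimensional subspace has dimension at most $j$. Hence $\dim E_*\le n-3$.

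Finally, let $n=3$, and suppose that distinct points $X_k\in E_*$ converge to $X\in E$. Rescale about $X$ by $|X_k-X|^{-1}$. Along a subsequence, the rescaled sets converge to a minimal cone, and the points $X_k$ converge to a point other than its vertex. A tangent cone at that point contains a line of symmetry, so it is a model cone. Theorem 1 then applies to $E$ in a neighbourhood of $X_k$ for large $k$. This contradicts $X_k\in E_*$. ∎

*Proof of Corollary 3.* Apply Step 2 of §7 at a large scale where $E$ is close to $C$. By (10), there is a point $X_y\in E$ whose tangent cone is congruent to $C$. The density at $X_y$ equals the density at infinity. By (F3), $E$ is a cone with vertex $X_y$. Therefore $E=X_y+C$. ∎
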